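\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{dummy}{dummy}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{conjecture}[dummy]{Conjecture}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{lemma}[dummy]{Lemma}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\pt}{\mathrm{pt}}

\begin{document}

\title{Quantum Periods of Orbifold del Pezzo Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

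\begin{abstract}
We settle the mirror conjecture (Conjecture B) of Akhtar, Coates, Corti, Heuberger, Kasprzyk, Oneto, Petracci, Prince and Tveiten for all Fano polygons. The regularized quantum period of a generic $\bQ$-Gorenstein deformation of a toric del Pezzo surface is the classical period of its maximally mutable Laurent polynomials, under a triangular polynomial mirror map. The conjecture also predicts that this map is affine-linear. We prove this under a condition on ages, and show that it fails for $\bP(1,1,7)$. In every dimension, we show that a $\bQ$-Gorenstein toric degeneration of a Fano orbifold produces a mirror Laurent polynomial.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantum periods}

Let $X$ be a Fano orbifold: a smooth proper Deligne-Mumford stack over $\bC$, without stabilizers in codimension one, such that $-K_X$ is ample. The quantum period of $X$ collects the genus zero Gromov-Witten (GW) invariants \cite{AGV} with one descendant point insertion. These invariants depend on the following discrete data:
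\begin{itemize}
\item a curve class $\beta$;
\item a vector $k=(k_s)\in\bZ_{\geq0}^{\cS}$, where $\cS$ is the set of twisted sectors of age less than $1$, and $k_s$ is the number of insertions of the unit class $\mathbf 1_s$.
\end{itemize}
Put $\wt(s)=1-\mathrm{age}(s)>0$, $\wt(k)=\sum k_s\wt(s)$ and $|k|=\sum k_s$. Let $H^{ts}_X$ be the span of the $\mathbf 1_s$, with coordinates $\tau_s$. The \emph{regularized quantum period} is $\hG_X(\tau;t)=\sum_\delta \hG_\delta(\tau)t^\delta$, where $\hG_0=1$, $\hG_1=0$, and
\begin{equation}\label{eqn:G}
\hG_\delta(\tau)=\delta!\sum_{-K_X\cdot\beta+\wt(k)=\delta}
\Big\langle \prod_s\mathbf 1_s^{\otimes k_s},\ \pt\,\psi^{\delta-2}\Big\rangle_{0,|k|+1,\beta}\frac{\tau^k}{k!},\qquad \delta\geq2.
\end{equation}
Conventions for orbifold invariants differ by rescalings of the $\tau_s$, which do not affect our results.

The \emph{classical period} of a Laurent polynomial $f$ is $\pi_f(t)=\sum_\delta \mathrm{const}(f^\delta)t^\delta$. We say $f$ is a mirror of $X$ if $\pi_f=\hG_X$.

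\subsection{Fano manifolds: conjectures and results}

Coates-Corti-Galkin-Golyshev-Kasprzyk \cite{CCGGK} proposed to classify Fano manifolds through their mirrors. If $X$ degenerates to the toric variety $X_P$ of a polytope $P$, then $X$ is expected to have a mirror with Newton polytope $P$.

For manifolds this is well understood. Tonkonog \cite{To} proved that the disk potential of a monotone Lagrangian torus is a mirror, and Galkin-Mikhalkin \cite{GM} related such tori to toric degenerations. Mandel \cite{Ma} and Johnston \cite{Jo} expressed quantum periods by theta functions, in the setting of the Frobenius structure conjecture (see Keel-Yu \cite{KY}).

\subsection{Orbifold del Pezzo surfaces: conjectures and results}

Let $P$ be a Fano polygon. A generic $\bQ$-Gorenstein deformation $X$ of $X_P$ is usually still singular. In \cite{ACC}, an affine space $L^T_P$ of maximally mutable Laurent polynomials is attached to $P$. Conjecture B of \cite{ACC} predicts an affine-linear isomorphism $L^T_P\cong H^{ts}_X$ which matches classical and quantum periods.

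To our knowledge, the previous results are the following:
\begin{enumerate}
\item[(i)] the case where $X$ is smooth, so that $H^{ts}_X=0$ (see above);
\item[(ii)] computations for surfaces with $\frac13(1,1)$ points, partly conditional, by Oneto-Petracci \cite{OP};
\item[(iii)] the family $X_{1,1/3}$, treated recently by Gomez Saltachin \cite{GS}.
\end{enumerate}
The computations in (ii) and (iii) use explicit models of the surfaces. No such models are known for general $P$.

\subsection{Summary of results}

In the disk mirror theorems of Graber-Zaslow \cite{GZ} and Fang-Liu \cite{FL}, torus localization identifies a count of disks with the restriction of the $J$-function to a point. The quantum period is also such a restriction. Localization turns $\hG_\delta$ into a count of spheres which are assembled from $\delta$ disks. The counts of these disks are the coefficients of the mirror.

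\begin{enumerate}
\item[(i)] In any dimension, a $\bQ$-Gorenstein degeneration of a Fano orbifold to $X_P$ gives a family of mirrors with Newton polytope $P$ ({\bf Theorem \ref{thm:A}}).
\item[(ii)] For every Fano polygon this family is exactly $L^T_P$, and the mirror map is a triangular polynomial isomorphism ({\bf Theorem \ref{thm:B}}). It is affine-linear under a condition on ages, which holds for all surfaces with $\frac13(1,1)$ points.
\item[(iii)] For $\bP(1,1,7)$ there is no affine-linear mirror map ({\bf Proposition \ref{pro:117}}). So the word ``affine-linear'' in Conjecture B must be replaced by ``polynomial'', and the conjecture is then true.
\end{enumerate}

We borrow several ideas. The description of the $J$-function by based maps goes back to Givental \cite{Gi} and Braverman \cite{Br}. Curves with a fixed pointed domain are counted in \cite{KY,Ma}. The model $uu'=z+1$ for wall-crossing is due to Auroux \cite{Au}. The coordinates on $L_P^T$ in Section \ref{sec:end} are in the spirit of \cite{CKPT}. The new step is a factorization of the virtual count which needs no description of the bubbles that contribute to it.

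\subsection{Outline of the paper}
In Section \ref{sec:geometry}, we review degenerations and mutations. In Section \ref{sec:GW}, we write the quantum period as a sum of multiplicities and prove a gluing formula. Section \ref{sec:conj} states the conjecture and the theorems, which are proved in Section \ref{sec:proof}. Section \ref{sec:formula} contains explicit formulae.

\section{Geometry of Toric Degenerations}\label{sec:geometry}

\subsection{Fano polytopes}
Let $N\cong\bZ^d$, and let $P\subset N\otimes\mathbb R$ be a Fano polytope: its vertices are primitive lattice points, and $0$ is an interior point. Let $X_P$ be the toric variety of the fan over the faces of $P$, with open torus $T$ and toric boundary $D$. Define
$$a_P(v)=\min\{\lambda\geq0\mid v\in\lambda P\},\qquad P^\vee=\{m\mid\langle m,P\rangle\geq-1\}.$$
A punctured arc in $T$ with vanishing orders $v\in N$ meets $D$ with multiplicity $a_P(v)$.

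\subsection{Degenerations}\label{sec:deg}
A \emph{degeneration} consists of a flat projective morphism $\cX\to B$ with normal fibers $X_b$, where $B$ is smooth with base point $0$, a section $\sigma$ of $\omega^{[-1]}_{\cX/B}$, and a dense Zariski open set $B^\circ\subset B$. We require the following.
\begin{enumerate}
\item[D1.] $-K_{\cX/B}$ is $\bQ$-Cartier and relatively ample. The section $\sigma$ cuts out an anticanonical divisor $D=D_b$ on each fiber. We write $U_b=X_b-D_b$, and assume that $U_0$ is smooth.
\item[D2.] Over $B^\circ$, the fibers are the coarse spaces of a smooth family of Fano orbifolds $\fX_b$. Their twisted sectors form a trivial local system near $0$.
\end{enumerate}
We write $X$ for any $\fX_b$. A $\bQ$-Gorenstein degeneration of Fano orbifolds to $X_P$ over a curve has this form after a base change, with $U_0=T$. Indeed, $H^1(X_P,-K)=0$, so the toric anticanonical section extends.

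\subsection{Deformations of del Pezzo surfaces}\label{sec:qG}
Let $d=2$. Let $E$ be an edge of $P$ of lattice height $r$ and lattice length $w=nr+\ell$, where $0\leq\ell<r$. We use two facts from \cite{ACC}.
\begin{enumerate}
\item[Q1.] The singularity of $X_P$ associated to $E$ is $\{\xi\eta=\zeta^w\}/\mu_r$. Its $\bQ$-Gorenstein deformations are
$$\{\xi\eta=\zeta^\ell(\zeta^{nr}+b_1\zeta^{(n-1)r}+\cdots+b_n)\}/\mu_r .$$
It is rigid if $n=0$. A general fiber is smooth if $\ell=0$. Otherwise its only singular point is the origin, which is rigid.
\item[Q2.] A del Pezzo surface with cyclic quotient singularities has no local-to-global obstructions to $\bQ$-Gorenstein deformations.
\end{enumerate}
Since $H^1(-K)=0$, a pair consisting of such a surface and an anticanonical section has a versal deformation with smooth base $B$. It is versal at nearby points too. Let $B^\circ$ be the locus where all singularities are rigid. Then D2 holds by Q1. For surfaces we always use these versal families.

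\subsection{Mutations}\label{sec:mut}
Write $v=(i,h)\in N=\bZ^2$, with Laurent monomial $\sx^i\sy^h$. Suppose that the maximum $r$ of $h$ on $P$ is attained on an edge $E$ of length $w\geq r$. The \emph{mutation} at $E$ is
\begin{equation}\label{eqn:mut}
\sum_h g_h(\sx)\sy^h\ \longmapsto\ \sum_h(1+\sx)^{-h}g_h(\sx)\sy^h .
\end{equation}
The mutated Fano polygon $P'$ is obtained from $P$ by moving the right end of the slice at height $h$ by $-h$. We write $h^\pm=\max(\pm h,0)$.

We recall the pencil of Ilten \cite{Il} which joins $X_P$ to $X_{P'}$. For $(\alpha,\gamma)\neq(0,0)$, let
$$U_{\alpha,\gamma}=\{uu'=\alpha z+\gamma\}\subset\bC^2\times\bC^*.$$
Its coordinate ring has a basis $e_{j,a}$, where $e_{j,a}=z^au^j$ for $j\geq0$ and $e_{j,a}=z^a(u')^{-j}$ for $j<0$. Let $S_c$ be the span of those $e_{j,a}$ with $(j,a+j^-)\in cP^\vee$, or equivalently $(j,a)\in cP'^\vee$. Put
$$Y_{\alpha,\gamma}=\mathrm{Proj}\bigoplus_{c\geq0} S_c,\qquad \sigma=1\in S_1.$$
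Then $Y_{1,0}=X_P$ and $Y_{0,1}=X_{P'}$, with torus coordinates $(u,z)$, and $\{\sigma\neq0\}=U_{\alpha,\gamma}$. For $\alpha,\gamma>0$, rescaling $z$ and $u'$ identifies the fiber with $Y:=Y_{1,1}$. The graded ring is the Gorenstein anticanonical ring on the toric fibers, hence on all fibers, and the pencil is $\bQ$-Gorenstein (see also \cite{ACC}).

Near the fixed point associated to $E$, the pencil is
\begin{equation}\label{eqn:local}
\{\xi\eta=\zeta^{w-r}(\alpha\zeta^r+\gamma)\}/\mu_r,\qquad z=\zeta^r .
\end{equation}
We identify the twisted sectors of the generic deformations of $X_P$, $Y$ and $X_{P'}$ along the path $\alpha,\gamma\geq 0$.

\begin{lemma}\label{lem:arc}
Consider a punctured arc in $U_{1,1}$ with $\ord\,u=i$ and $\ord\,z=h$. If $h=0$, assume that $z(0)\neq-1$. The arc meets $D\subset Y$ with multiplicity
$$a(i,h):=\max\{a_P(i,h),a_P(i+h^+,h)\}=\max\{a_{P'}(i,h),a_{P'}(i+h^-,h)\}.$$
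Suppose that $a(i,h)=1$, and that one of these four points is a vertex of the corresponding polygon. If the leading coefficients of the arc are general, it meets $D$ transversally at a smooth point of $Y$.
\end{lemma}
\begin{proof}
We have $\ord\,u'=-h^--i$. So for $m=(j,a+j^-)$,
$$\ord\,e_{j,a}=\min\{\langle m,(i,h)\rangle,\langle m,(i+h^+,h)\rangle\}.$$
For divisible $c$, the space $S_c$ generates $\cO(cD)$. Hence the multiplicity is $-\frac1c\min\ord\,e_{j,a}$, where $e_{j,a}$ runs over the basis of $S_c$. This is the first formula, and the second is proved in the same way.

Now let one of the points be a vertex of $P$; the case of $P'$ is the same. The minimum is attained along the dual edge of $cP^\vee$. The ratio of two basis elements on this edge, with the same sign of $j$, is a monomial of order zero. Its value at $0$ varies with the leading coefficients. So the monomial valuation $(i,h)$ is centered on a curve in $Y$. As $(i,h)$ is primitive, it is the valuation of a component of $D$, of multiplicity $a(i,h)=1$. A general arc crosses this component transversally at a general point.
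\end{proof}

\section{Gromov-Witten Invariants}\label{sec:GW}

Fix a degeneration of any dimension $d$, and an integer $\delta\geq1$. Choose $R>0$ such that $RD$ is Cartier and relatively very ample, and $R\,\wt(s)\in\bZ$ for all $s\in\cS$.

\subsection{Based maps and weight divisors}
A \emph{based map} is a genus zero stable map $(f,\rho):C\to X_b\times\bP^1$, of degree one over $\bP^1$, with marked points labeled by elements of $\cS$. We require that $\rho^{-1}(\infty)$ is a single unmarked point, which maps to a point $x\in U_b$.

The curve $C$ consists of a \emph{main component} $\bP^1$ and of \emph{tails}, which are the trees contracted by $\rho$. The \emph{weight divisor} is the effective $\bQ$-divisor on $\bA^1$ given by
$$
\sw=(f|_{\bP^1})^*D+\sum_{\text{tails }C'}(D\cdot f_*C')[\rho(C')]+\sum_{\text{markings }q}\wt(q)[\rho(q)].
$$
Let $\cM$ be the reduced stack of based maps for which $\sw$ is integral of degree $\delta$. We regard $\sw$ as a monic polynomial in $t$, that is, as a point of $\bA^\delta$. Let
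$$S=\{(b,x,\sw)\mid b\in B,\ x\in U_b,\ \sw\in\bA^\delta\}.$$

Embed $X_b$ by $|RD|$, so that $\sigma^R$ is a coordinate. Let $\hat x$ be the lift of $x$ to the affine cone with $\sigma^R(\hat x)=1$. Let $\cQ\to S$ be the scheme of tuples $(y,(q_s)_{s\in\cS})$, where $y(t)$ is a polynomial map to the affine cone over $X_b$ with leading coefficient $\hat x$, the $q_s(t)$ are monic polynomials, and
$$\sw^R=\sigma^R(y)\prod_s q_s^{R\,\wt(s)} .$$
Replace each tail $C'$ by a zero of $y$ of order $R(D\cdot f_*C')$, and record the markings by the $q_s$. By Givental's main lemma \cite{Gi}, this defines a proper morphism $\cM\to\cQ$.

We say $x_0\in U_0$ is \emph{good} if no nonconstant map $\bA^1\to U_0$ passes through it.

\begin{lemma}\label{lem:proper}
\begin{enumerate}
\item[(a)] For $b\in B^\circ$, the coarse map of a based twisted stable map to $\fX_b\times\bP^1$, with markings in the sectors $s\in\cS$, has an integral weight divisor.
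\item[(b)] If $x_0$ is good, then $\cQ\to S$ is finite over all $(b,x,\sw)$ with $(b,x)$ near $(0,x_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Work modulo $\bZ$, with the line bundle $f^*K^{-1}$. Its degree on a tail is the sum of its ages at the markings and at the attaching node. The order of $\sigma$ on the main component is the age at the other branch of this node, and the two ages at a node cancel. So the first two terms of $\sw$ at a point $p$ add up to the sum of the ages of the markings over $p$. The same holds if there is no tail over $p$.

(b) Rescaling $t$ makes $\cQ\to S$ a map of families of affine cones with positive weights. Suppose that $(b,x)=(0,x_0)$ and $\sw=t^\delta$. Then the $q_s$ are powers of $t$, and $y$ defines a map $\bP^1-\{0\}\to U_0$ through $x_0$. This map is constant, so $y$ is a power of $t$ times $\hat x_0$. Thus the preimage of the vertex consists of vertices. This condition is open in $(b,x)$, and it implies finiteness.
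\end{proof}

\subsection{Localization}
Let $S^\circ\subset S$ be the preimage of $B^\circ$. The stack of based twisted stable maps over $B^\circ$ is proper over $\cM|_{S^\circ}$, and its virtual dimension is $\dim B+d+\delta=\dim S$. We push its virtual class forward to $\cM|_{S^\circ}$, dividing by $k!$ to forget the order of the markings.

Let $\cN\subset\cM$ be an analytic open set which is proper over a ball $V\subset S$. Since $V\cap S^\circ$ is connected, the virtual class of $\cN$ pushes forward to a rational multiple of $[V\cap S^\circ]$. We call this number the \emph{virtual degree} of $\cN$.

\begin{proposition}\label{pro:loc}
Near a good point, the virtual degree of the part of $\cM$ with markings $k$ is the coefficient of $\tau^k$ in $\hG_\delta$.
\end{proposition}
\begin{proof}
Fix $b\in B^\circ$ and $x$ near the good point. Let $\bC^*$ act on the $t$-line with weight $\hbar$. By Lemma \ref{lem:proper}, the map $\sw$ from the based twisted maps to $\bA^\delta$ is proper and equivariant. So the virtual class pushes forward to $\nu[\bA^\delta]$, where $\nu$ is the virtual degree. The weights on $\bA^\delta$ are $\hbar,2\hbar,\ldots,\delta\hbar$, so the equivariant integral of $1$ is $\nu/(\delta!\,\hbar^\delta)$.

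A fixed map is constant on the main component, and it has a single tail, attached at $t=0$ by an untwisted node mapping to $x$. By virtual localization, the same integral is
$$\frac1{k!}\sum_\beta\Big\langle\prod_s\mathbf 1_s^{\otimes k_s},\frac{\pt}{\hbar(\hbar-\psi)}\Big\rangle_{0,|k|+1,\beta}.$$
The fixed locus has virtual dimension $\delta-2$. The result follows from \eqref{eqn:G}; for $\delta=1$ both sides vanish.
\end{proof}

\subsection{Multiplicities}
Let $x$ be good, and let $\sw=\prod_{l=1}^\delta(t-p_l)$ have distinct roots. A point of $\cQ$ over $(0,x,\sw)$ is called a \emph{main curve}. It amounts to a map $f:\bP^1\to X_0$ and vectors $k_l\in\bZ^{\cS}_{\geq0}$ such that
\begin{equation}\label{eqn:main}
f(\infty)=x,\qquad f^{-1}(D)\subset\{p_1,\ldots,p_\delta\},\qquad \ord_{p_l}f^*D+\wt(k_l)\leq1 .
\end{equation}
Here $k_l$ records the markings over $p_l$. The deficit in the inequality is the degree of the tail over $p_l$.

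A main curve $\Gamma$ has a small neighborhood in $\cQ$ which is finite over a ball in $S$. Define the \emph{multiplicity} $m(\Gamma)\in\bQ$ to be the virtual degree of its preimage in $\cM$. By Proposition \ref{pro:loc},
\begin{equation}\label{eqn:sum}
\hG_\delta(\tau)=\sum_\Gamma m(\Gamma)\,\tau^{k_1+\cdots+k_\delta}.
\end{equation}
The definition also gives \emph{conservation of number}. For any $(b,x',\sw')$ near $(0,x,\sw)$, whether or not $b\in B^\circ$,
\begin{equation}\label{eqn:cons}
m(\Gamma)=\sum_{\Gamma'\text{ near }\Gamma}m(\Gamma'),
\end{equation}
where $\Gamma'$ runs over the main curves in $X_b$ with data $(x',\sw')$. For surfaces, $m(\Gamma')$ may be computed in any versal family of $(X_b,\sigma)$, since two such families are smoothly equivalent.

\begin{lemma}\label{lem:pos}
Suppose that $k_l=0$ and $\ord_{p_l}f^*D=1$ for all $l$. Then $m(\Gamma)\geq0$. If moreover $f$ maps into the smooth locus of $X_0$ and $(x,\sw)$ is general, then $m(\Gamma)=1$.
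\end{lemma}
\begin{proof}
There is no room for a tail, so $f$ is the only based map over $\Gamma$. All nearby twisted maps are therefore ordinary maps $\bP^1\to\fX_b$. Those through a general point are free, so the virtual degree is an actual count.

In the second case $f$ itself is free. Then $\cM$ is smooth over $B$ at $f$, of the expected dimension. The map $\cM\to S$ is quasi-finite there, hence \'etale for general $(x,\sw)$.
\end{proof}

\subsection{Gluing}
Let $C_\epsilon=\{tt'=\epsilon\}\subset\bP^1\times\bP^1$, with base point $t=\infty$. Place some of the points $p_l$ at fixed nonzero values of $t$, and the others at fixed nonzero values of $t'$. Let $\Gamma_1$ be a main curve on the $t$-branch of $C_0$, whose value at the node is good. Let $\Gamma_2$ be a main curve on the $t'$-branch, based at this value.

\begin{proposition}\label{pro:glue}
Suppose that $\Gamma_1\cup\Gamma_2$ extends to a holomorphic family of main curves $\Gamma_\epsilon:C_\epsilon\to X_0$, with the same vectors $k_l$. Suppose that for all small $\epsilon$, including $0$, no other main curve with these data is close to $\Gamma_1\cup\Gamma_2$ outside small disks around the $p_l$. Then
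$$m(\Gamma_\epsilon)=m(\Gamma_1)m(\Gamma_2),\qquad\epsilon\neq0.$$
\end{proposition}
\begin{proof}
Consider based maps to $X_b\times C_\epsilon$, with $b$ and $\epsilon$ varying, which have no tail or marking over the node and send the node into $U_b$. The weight divisor still varies algebraically. Indeed, apart from the markings, $R\sw$ is the Knudsen-Mumford divisor of $R\rho_*[\cO\to f^*\cO(RD)]$, as in \cite{FP}. So this moduli space maps to the smooth space of parameters $(b,x,\epsilon,p_1,\ldots,p_\delta)$. Over $B^\circ$, the virtual class is defined relative to the stack of domain curves, which is smooth over the $\epsilon$-line. It therefore commutes with fixing $\epsilon$.

Let $K$ be the set of maps with $b=0$ and $\epsilon=0$ which lie over $\Gamma_1\cup\Gamma_2$. It is compact, and by hypothesis it is open in its fiber. So $K$ has a neighborhood $\cN$ which is proper over a ball of parameters. We compute the virtual degree of $\cN$ in two ways.

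At $\epsilon=0$ the node is untwisted. The moduli space is the fiber product over $U_b$ of the two spaces of based maps, and the splitting axiom \cite{AGV} gives $m(\Gamma_1)m(\Gamma_2)$.

At $b=0$ and small $\epsilon\neq0$, the maps in $\cN$ lie over $\Gamma_\epsilon$, by hypothesis. Conversely, a map over $\Gamma_\epsilon$ has its tails and markings over the $p_l$, and its main component converges without bubbling as $\epsilon\to0$. So every limit of such maps lies in $K$, and they all belong to $\cN$ for small $\epsilon$. Hence the virtual degree is $m(\Gamma_\epsilon)$.
\end{proof}

\section{The Mirror Conjecture}\label{sec:conj}

\subsection{Maximally mutable Laurent polynomials}
Let $P$ be a Fano polygon. Following \cite{ACC}, let $L^T_P$ be the affine space of Laurent polynomials $g$ with Newton polygon $P$ and zero constant term which satisfy two conditions.
\begin{enumerate}
\item[M1.] (Maximal mutability.) Along every sequence of mutations of polygons starting at $P$, the transforms \eqref{eqn:mut} of $g$ are Laurent polynomials with the corresponding Newton polygons.
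\item[M2.] ($T$-binomial edge coefficients.) On an edge of height $r$ and length $nr+\ell$, the coefficients of $g$ are those of $(1+\sx)^{nr}$ if $\ell=0$, and those of $(1+\sx)^{nr}(1+\sx^\ell)$ if $0<\ell<r$.
\end{enumerate}

\begin{conjecture}[{\cite[Conjecture B]{ACC}}]\label{conjB}
Let $X$ be a generic $\bQ$-Gorenstein deformation of $X_P$. There is an affine-linear isomorphism $\varphi:L^T_P\to H^{ts}_X$ such that $\hG_X(\varphi(g);t)=\pi_g(t)$ for all $g\in L_P^T$.
\end{conjecture}

\subsection{Statement of the theorems}

\begin{theorem}\label{thm:A}
Let a Fano orbifold $X$ of any dimension degenerate to $X_P$ as in Section \ref{sec:deg}, with $U_0=T$. There is a family of Laurent polynomials
\begin{equation}\label{eqn:f}
f_\tau=\sum_{a_P(v)+\wt(k)\leq1}c_{v,k}\,\tau^k\,\sx^v,\qquad c_{v,k}\in\bC,
\end{equation}
such that $\hG_X(\tau;t)=\pi_{f_\tau}(t)$. Its constant term is $0$, its coefficients at the vertices of $P$ are $1$, and its coefficients on $\partial P$ are nonnegative.
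\end{theorem}

\begin{theorem}\label{thm:B}
Let $P$ be any Fano polygon, and let $X$ be a generic $\bQ$-Gorenstein deformation of $X_P$. Then $\tau\mapsto f_\tau$ is an isomorphism $H^{ts}_X\to L_P^T$. There are affine coordinates $(\lambda_s)_{s\in\cS}$ on $L^T_P$ such that
\begin{equation}\label{eqn:tri}
\lambda_s(f_\tau)=c_s\tau_s+F_s(\tau),\qquad c_s\neq0,
\end{equation}
where $F_s$ is a polynomial of weighted degree at most $\wt(s)$ in the variables of weight less than $\wt(s)$.

Thus Conjecture \ref{conjB} holds with a polynomial isomorphism $\varphi$. It holds as stated whenever $\wt(s)+\wt(s')>\wt(s'')$ for all $s,s',s''\in\cS$.
\end{theorem}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proof}

\subsection{Multiplicative functions}
Let $A$ be a finite set with a map to a lattice $\Lambda$. A multiset of elements of $A$ is \emph{balanced} if its image has sum zero. Let $m$ be a homomorphism from the monoid of balanced multisets to $(\bC,\times)$. A \emph{lift} of $m$ is a function $c:A\to\bC$ such that $m(\{a_1,\ldots,a_\delta\})=\prod c(a_l)$ for all balanced multisets.

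\begin{lemma}\label{lem:lift}
Let $A_0\subset A_1\subset A$, and suppose that $A_0$ positively spans $\Lambda\otimes\bQ$. Suppose that $m=1$ on balanced multisets in $A_0$, and $m\geq0$ on balanced multisets in $A_1$. Then $m$ has a lift with $c=1$ on $A_0$ and $c\geq0$ on $A_1$. Any two lifts differ by a character of $\Lambda$.
\end{lemma}
\begin{proof}
Let $A'$ be the set of elements which occur in a balanced multiset with $m\neq0$. It contains $A_0$. Adding such multisets, we get a balanced multiset $\kappa$ with support $A'$ and $m(\kappa)\neq0$. Every balanced multiset in $A'$ is a summand of a multiple of $\kappa$, so $m$ does not vanish on it. Every relation in $\bZ^{A'}$ is a difference of balanced multisets. So $m$ extends to a character of the lattice of relations, and then to a character $c$ of $\bZ^{A'}$. Setting $c=0$ outside $A'$ gives a lift.

For each $a\in A$, a positive multiple of $a$ can be balanced by elements of $A_0$. This shows that every lift has support $A'$. The ratio of two lifts is trivial on relations, so it comes from a character of $\Lambda$.

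It also shows that every relation in $A_1\cap A'$ is a difference of balanced multisets in $A_1\cap A'$. So $c/|c|$ agrees on $A_1\cap A'$ with a character of $\Lambda$, which we remove. In the same way, $c$ then agrees on $A_0$ with a positive real character, which we also remove.
\end{proof}

We call such a lift \emph{normalized}.

\subsection{Toric degenerations}\label{sec:toric}
Let $X_0=X_P$. Every $x\in T$ is good. By \eqref{eqn:main}, the main curves are
\begin{equation}\label{eqn:toric}
f(t)=x\cdot\prod_{l=1}^\delta(t-p_l)^{v_l},\qquad \sum_l v_l=0,\qquad a_P(v_l)+\wt(k_l)\leq1 .
\end{equation}
Let $A$ be the set of pairs $(v,k)$ with $a_P(v)+\wt(k)\leq1$, mapping to $N$ by $(v,k)\mapsto v$. For fixed $(x,p)$, main curves correspond bijectively to balanced sequences in $A$.

The space of parameters $(x,p_1,\ldots,p_\delta)$ is connected. By \eqref{eqn:cons}, the multiplicity does not depend on the parameters. In particular it is unchanged by permuting the sequence, so it is a function $m_P$ of the multiset.

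Given two balanced multisets, indexed by $I_1$ and $I_2$, the formula
$$x\cdot\prod_{l\in I_1}(1-p_l/t)^{v_l}\prod_{l\in I_2}(1-t'/p_l)^{v_l}$$
defines a family of main curves on $C_\epsilon$. A nearby main curve has the same winding numbers around the $p_l$, so it belongs to this family. By Proposition \ref{pro:glue}, $m_P$ is a homomorphism.

Let $A_0$ be the set of vertices of $P$, and $A_1$ the set of lattice points of $\partial P$, both with $k=0$. A curve \eqref{eqn:toric} for which all $v_l$ are vertices lies in the smooth locus of $X_P$. By Lemma \ref{lem:pos}, the hypotheses of Lemma \ref{lem:lift} hold. Choose a normalized lift $c_{v,k}$, and define $f_\tau$ by \eqref{eqn:f}. Then \eqref{eqn:sum} reads
$$\hG_\delta(\tau)=\sum_{v_1+\cdots+v_\delta=0}\ \sum_{k_1,\ldots,k_\delta}\prod_l c_{v_l,k_l}\tau^{k_l}=\mathrm{const}(f_\tau^\delta).$$
The case $\delta=1$ shows that the constant term of $f_\tau$ is zero. This completes the proof of Theorem \ref{thm:A}.

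We call any $f_\tau$ obtained in this way a \emph{normalized mirror} for $P$.

\subsection{Mutation}
From now on $d=2$. We use the notation of Section \ref{sec:mut}.

\begin{proposition}\label{pro:mut}
The mutation \eqref{eqn:mut} of a normalized mirror for $P$ is a normalized mirror for $P'$.
\end{proposition}
\begin{proof}
We compute the multiplicities in $Y$, and then let $Y$ degenerate to $X_P$ and to $X_{P'}$.

\medskip\noindent\emph{Step 1: main curves in $Y$.}
A point $x=(u_0,z_0)\in U_{1,1}$ with $z_0\neq-1$ is good: along a map from $\bA^1$, first $z$ and then $u$ must be constant. On a main curve,
$$z(t)=z_0\prod_l(t-p_l)^{h_l},\qquad\sum_l h_l=0 .$$
Let $H=\sum h_l^+$. We restrict to the dense Zariski open set of parameters $(x,p)$ where, for each of the finitely many possible sequences $(h_l)$, the function $z+1$ has $H$ simple zeros, none of them at a point $p_l$. Each of these zeros is a zero of exactly one of $u$ and $u'$. Hence
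$$u(t)=u_0\prod_l(t-p_l)^{i_l}\prod_{q\in J}(t-q),$$
where $J$ is a subset of the zeros with $|J|=-\sum i_l$.

A \emph{type} is a triple $(i,h,k)$ with $a(i,h)+\wt(k)\leq1$. By Lemma \ref{lem:arc}, a main curve is a sequence of types together with such a subset $J$. The main curves form a covering space of the parameter set, on which $m$ is locally constant.

Proposition \ref{pro:glue} applies to any two main curves with general parameters. We glue the functions $z$ as in Section \ref{sec:toric}, and take the union of the subsets $J$. A nearby main curve is determined by the winding numbers of $z$ and $u$ around the $p_l$ and around the zeros of $z+1$.

Call $(i,h,0)$ a \emph{vertex type} if it satisfies the second hypothesis of Lemma \ref{lem:arc}. As $x$ varies, the leading coefficient of $u^h/z^i$ at a point of this type varies. So Lemmas \ref{lem:arc} and \ref{lem:pos} give
\begin{equation}\label{eqn:one}
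m(\Gamma)=1\quad\text{if all points of $\Gamma$ have vertex type, for every }J.
\end{equation}
Each vertex $(i,h)$ of $P$ gives a vertex type. It is $(i-h,h,0)$ if $h>0$ and the vertex is the right end of its slice, and it is $(i,h,0)$ otherwise. A relation with positive coefficients among all vertices of $P$ therefore gives a sequence of vertex types. For this sequence $0<|J|<H$, because $E$ has both a left and a right end.

\medskip\noindent\emph{Step 2: $m$ does not depend on $J$.}
We first find the monodromy of the zeros of $z+1$ as $z_0$ varies, for $H>0$ and general $p$. The critical points of $z$ over $\bC^*$ are the zeros of $\sum h_l/(t-p_l)$. They are simple by Sard's theorem. Their critical values are distinct, because the derivative of $\log z(q)$ with respect to $p_l$, at a critical point $q$, is $-h_l/(q-p_l)$.

So the branch cycles of $z$ over $\bC^*$ are transpositions. The normal subgroup which they generate is the product of the symmetric groups of its orbits. These orbits define an intermediate cover of the $z$-line which is unramified over $\bC^*$. Hence $z=\phi^g$ for a rational function $\phi$ and an integer $g\geq1$, and the orbits are the fibers of $\phi$. We call them \emph{blocks}. It follows that $m$ depends on $J$ only through the number of its elements in each block.

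Now let $\Gamma$ and $\Gamma'$ differ only in their subsets $J$ and $J'$. We may assume $H>0$. By Step 1, there is a sequence of vertex types, with $H_0$ zeros and with subsets of size $j_0$, such that $j_0\geq H^2$ and $H_0-j_0\geq H^2$. Glue it to $\Gamma$ and to $\Gamma'$. The glued function $z$ has $g$ blocks, where $g$ divides all the $h_l$, so $g\leq H$. Each block has $H/g$ zeros on the first branch and $H_0/g$ zeros on the second.

Choose a subset $J_0$ of size $j_0$ on the second branch, with between $H$ and $H_0/g-H$ elements in each block. Then we can choose $J_0'$ of size $j_0$ such that $J\cup J_0$ and $J'\cup J_0'$ have the same number of elements in each block. The two glued curves have equal multiplicities. By Proposition \ref{pro:glue} and \eqref{eqn:one}, $m(\Gamma)=m(\Gamma')$.

\medskip\noindent\emph{Step 3: factorization.}
By Step 2, $m$ is a multiplicative function $m_Y$ of the multiset of types. Let $A$ consist of the types and two symbols $\mathbf u,\mathbf u'$. Map $A$ to $\Lambda=\bZ^3$ by
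$$(i,h,k)\mapsto(h,i,h^+),\qquad\mathbf u\mapsto(0,1,-1),\qquad\mathbf u'\mapsto(0,0,-1).$$
A balanced multiset is exactly the multiset of types of a main curve, together with $|J|$ copies of $\mathbf u$ and $H-|J|$ copies of $\mathbf u'$.

Let $A_0$ consist of $\mathbf u,\mathbf u'$ and the vertex types. By the end of Step 1, it positively spans $\bQ^3$. Let $A_1$ consist of $\mathbf u,\mathbf u'$ and the types with $a(i,h)=1$. By \eqref{eqn:one} and Lemma \ref{lem:pos}, we may apply Lemma \ref{lem:lift}. We obtain numbers $y_{i,h,k}$, equal to $1$ on vertex types and nonnegative when $a(i,h)=1$, such that
$$m_Y=\prod_l y_{i_l,h_l,k_l}.$$
Define
$$W_\pm=\sum_{\text{types}}y_{i,h,k}\,\tau^k\,\sx^i\sy^h(1+\sx)^{h^\pm}.$$
Then $W_-$ is the mutation of $W_+$.

\medskip\noindent\emph{Step 4: the two limits.}
Let $\alpha=1$ and $\gamma\to0$, with general fixed $(u_0,z_0,p)$. Exactly $h_l^+$ zeros of $z+\gamma$ tend to $p_l$. If $j_l$ of them lie in $J$, the limit is the curve \eqref{eqn:toric} with $v_l=(i_l+j_l,h_l)$. By \eqref{eqn:cons},
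$$m_P\big(\{((i_l,h_l),k_l)\}\big)=\prod_l\ \sum_{j=0}^{h_l^+}\binom{h_l^+}{j}\,y_{i_l-j,h_l,k_l},$$
where $y=0$ on triples which are not types. So the coefficients of $W_+$ form a lift of $m_P$.

This lift is normalized. Indeed, by Lemma \ref{lem:arc}, each type contributes to $W_+$ along a segment contained in $P$. A vertex of $P$ lies on just one such segment, as an end point, and that type is a vertex type. A segment which meets $\partial P$ comes from a type with $a(i,h)=1$.

Next let $\gamma=1$ and $\alpha\to0$. Now $h_l^-$ zeros of $\alpha z+1$ tend to $p_l$. The same argument shows that $W_-$ is a normalized mirror for $P'$.

\medskip\noindent\emph{Step 5: comparison.}
Let $f_\tau$ be any normalized mirror for $P$. By Lemma \ref{lem:lift}, $f_\tau=\chi\cdot W_+$ for a character $\chi$ of $N$. This character is trivial on the vertices, so it has finite order. It is positive, hence trivial, on the boundary support of $W_+$.

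On the edge $E$, the polynomial $W_+$ is $(1+\sx)^r$ times a nonzero polynomial with nonnegative coefficients. So it contains two consecutive monomials, and $\chi(1,0)=1$. Therefore the mutation of $f_\tau$ is $\chi\cdot W_-$.

Finally, a boundary term of $W_-$ comes from types with $a(i,h)=1$ and $y_{i,h,0}>0$. Such a type also contributes to the boundary support of $W_+$, at the same height $h$. So $\chi$ is trivial on the boundary support of $W_-$, and $\chi\cdot W_-$ is normalized.
\end{proof}

\subsection{Rigid edges}
Let $E$ be an edge with end points $v',v''$, of height $r$ and length less than $r$. The corresponding singularity is rigid. It is $[\bC^2/G]$ with $G=N/(\bZ v'+\bZ v'')$. Its twisted sectors of age less than $1$ correspond to the interior lattice points $v$ of the triangle with vertices $0,v',v''$. We write $s(v)$ for the sector of $v$; its age is $a_P(v)$.

\begin{lemma}\label{lem:rigid}
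Let $v$ be a lattice point in the interior of the cone over $E$. Suppose that $a_P(v)+\wt(k)=1$ and $|k|\leq1$. Then $c_{v,k}\neq0$ if and only if $a_P(v)<1$ and $k$ consists of one marking in the sector $s(v)$.
\end{lemma}
\begin{proof}
Choose a balanced multiset which consists of $e\geq1$ copies of $(v,k)$ and of vertices. Its main curve $\Gamma$ has multiplicity $c_{v,k}^e$. There is no room for a tail of positive degree, and a contracted tail needs two markings. So all twisted maps near $\Gamma$ have irreducible domain.

Let $p_l$ be a point with $v_l=v$. A small disk around $p_l$ maps into a neighborhood of the singular point, where the family is trivial. The monodromy along the boundary of the disk is the class of $v$ in $G$, which is nonzero. So the disk must contain a marking in the sector of $v$. This proves that the condition is necessary.

Conversely, suppose that it holds. Then $\Gamma$ lifts to a twisted map $f$ to the orbifold $\fX_P$ of $X_P$. The image passes only through smooth points and the rigid singular point, so the family of orbifolds extends smoothly along it. The vector fields of $T$ generate $f^*T_{\fX_P}$ generically, so $H^1(f^*T_{\fX_P})=0$. The moduli space is therefore smooth of the expected dimension at $f$, which is isolated in its fiber over $S$. Hence $m(\Gamma)>0$.
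\end{proof}

\subsection{The mirror map}\label{sec:end}
Let $f_\tau$ be a normalized mirror for $P$. It has zero constant term, and it satisfies M1 by repeated use of Proposition \ref{pro:mut}.

Let $E$ be an edge of height $r$ and length $nr+\ell$. Mutate $n$ times at $E$. Let $P_E$ be the resulting polygon and $E'$ its face at height $r$, which has length $\ell$. For $g$ satisfying M1, let $g^E$ be its transform. By Proposition \ref{pro:mut}, $f^E_\tau$ is a normalized mirror for $P_E$.

If $\ell=0$, then $E'$ is a vertex, with coefficient $1$. If $\ell>0$, then by Lemma \ref{lem:rigid} the coefficients of $f^E_\tau$ on $E'$ are those of $1+\sx^\ell$. Multiplying by $(1+\sx)^{nr}$ gives M2. So $f_\tau\in L^T_P$.

By Q1, the singular points of $X$ correspond to the edges $E$ with $\ell>0$. By \eqref{eqn:local}, the point which corresponds to $E$ is the rigid singular point of $E'$. So each $s\in\cS$ equals $s(v)$ for a unique edge $E$ and a unique interior lattice point $v$ of the triangle over $E'$. Define
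$$\lambda_s(g)=\text{the coefficient of $g^E$ at $v$}.$$
This is a linear function of $g$. By \eqref{eqn:f}, $\lambda_s(f_\tau)$ has weighted degree at most $1-a_{P_E}(v)=\wt(s)$. By Lemma \ref{lem:rigid}, the only variable of weight $\wt(s)$ which occurs in it is $\tau_s$, and it does occur. This proves \eqref{eqn:tri}. In particular, $\tau\mapsto(\lambda_s(f_\tau))_s$ is a polynomial automorphism of $\bC^{\cS}$.

It remains to show that the $\lambda_s$ separate the points of $L_P^T$. Suppose that $g\neq0$ is the difference of two elements of $L^T_P$, and that $\lambda_s(g)=0$ for all $s$. Then $g$ has no constant term and no terms on $\partial P$. So the maximum $\mu$ of $a_P$ on its support satisfies $0<\mu<1$. It is attained on $\mu E$ for some edge $E$, at height $h=\mu r$.

The slice $g_h$ is nonzero and is supported on $\mu E$. By M1 it is divisible by $(1+\sx)^{nh}$. The quotient is the slice of $g^E$ at height $h$, and it is supported on $\mu E'$. The end points of $\mu E'$ are not lattice points, because those of $E'$ are primitive. So every coefficient of the quotient is one of the numbers $\lambda_s(g)$. Hence $g_h=0$, a contradiction.

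Thus the $\lambda_s$ are affine coordinates on $L^T_P$, and $\tau\mapsto f_\tau$ is an isomorphism onto $L^T_P$. If $\wt(s)+\wt(s')>\wt(s'')$ for all $s,s',s''$, then no $F_s$ contains a product of two variables, so the isomorphism is affine-linear. This completes the proof of Theorem \ref{thm:B}.

\section{Explicit Mirror Formulae}\label{sec:formula}

\subsection{Surfaces with $\frac13(1,1)$ points}
Each singular point has one sector of age less than $1$, and its weight is $1/3$. So \eqref{eqn:tri} becomes
$$\lambda_s(f_\tau)=c_s\tau_s+\text{constant}.$$
Conjecture \ref{conjB} therefore holds as stated for all these surfaces which admit a $\bQ$-Gorenstein toric degeneration.

\subsection{$\bP(1,1,7)$}
Let $P$ have vertices $(0,1)$, $(1,-3)$, $(-1,-4)$. The only singularity of $X_P=\bP(1,1,7)$ is the rigid point $\frac17(1,1)$, so $X=X_P$. The lattice points $(0,-j)$, $j=1,2,3$, give the sectors $\mathbf 1_j$ of age $2j/7$.

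\subsubsection*{$B$-model:}
By Theorem \ref{thm:B}, $L^T_P$ has dimension three. So it consists of all
$$g_a=\sy+\frac{\sx}{\sy^3}+\frac1{\sx\sy^4}+\frac{a_1}{\sy}+\frac{a_2}{\sy^2}+\frac{a_3}{\sy^3},$$
and
\begin{equation}\label{eqn:pi}
\pi_{g_a}(t)=1+2a_1t^2+3a_2t^3+(4a_3+6a_1^2)t^4+\cdots .
\end{equation}

\subsubsection*{$A$-model:}
Let $p=c_1(\cO(1))$, and put $\nu=(l-k_1-2k_2-3k_3)/7$. By the mirror theorem for toric stacks \cite{CCIT1}, in the form used in \cite{CCIT2}, the extended $I$-function
$$
I=\hbar\sum_{l,k\geq0}\frac{Q^la^k}{\hbar^{|k|}k!}
\left(\frac{\prod_{b\leq0,\,b\equiv\nu}(p+b\hbar)}{\prod_{b\leq\nu,\,b\equiv\nu}(p+b\hbar)}\right)^2
\frac{\mathbf 1_{7\langle-\nu\rangle}}{\prod_{b=1}^l(7p+b\hbar)}
$$
equals the $J$-function at $\tau$, provided that $I=\hbar+\tau+O(\hbar^{-1})$. Here the congruences are modulo $\bZ$, and $\langle\cdot\rangle$ denotes the fractional part.

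The series is homogeneous with $\deg Q=9/7$ and $\deg a_j=1-2j/7$. So it has the required form, and only $l=0$ contributes to $\tau$. The contributing terms are those with $|k|=1$ and those with $k=(0,1,2)$, $(0,0,3)$, $(0,0,5)$.

\subsubsection*{Mirror Formula:}
We obtain
\begin{equation}\label{eqn:117}
\tau_1=a_1+\frac{a_2a_3^2}{98}+\frac{8a_3^5}{36015},\qquad
\tau_2=a_2+\frac{2a_3^3}{147},\qquad
\tau_3=a_3 .
\end{equation}
At $Q=1$, the coefficient of the unit class in $I/\hbar$ is the constant term of $\exp(g_a/\hbar)$. Hence $\hG_X(\tau(a);t)=\pi_{g_a}(t)$.

\begin{proposition}\label{pro:117}
For $X=\bP(1,1,7)$, there is no affine-linear map $\varphi$ as in Conjecture \ref{conjB}.
\end{proposition}
\begin{proof}
Suppose that $\hG_X(\varphi(g_a);t)=\pi_{g_a}(t)$ for all $a$. Since \eqref{eqn:117} is a bijection, $\varphi(g_a)=\tau(a')$ for some $a'$. Then $\pi_{g_{a'}}=\pi_{g_a}$, and \eqref{eqn:pi} gives $a'=a$. So $\varphi$ is the map \eqref{eqn:117}, which is not affine-linear.
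\end{proof}

\end{document}
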